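\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sM}{\mathsf M}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
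\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title[Borel summability of Liouville theory]{Borel summability of the semi-classical expansion of Liouville conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The correlation functions of Liouville conformal field theory have a formal expansion in powers of the coupling constant $\gamma$, around the metric with prescribed negative curvature. Its leading term is known to give the $\gamma\to0$ limit of the probabilistic theory.

We prove that the whole series is Borel summable, and that for small $\gamma$ its Borel sum is exactly the probabilistic correlation function. This holds on every compact oriented surface, with or without boundary, in the presence of conical singularities and corners. The proof continues the correlation functions to all complex central charges with large real part, and gives the semi-classical limit uniformly in that region.
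\end{abstract}

\maketitle

\section{Introduction}

\subsection{Liouville theory and its loop expansion}

Polyakov's path integral \cite{Pol} over the conformal metrics of a surface has been approached by mathematicians in two ways. One may expand it around its critical point, which gives a formal power series with geometric coefficients. One may also construct it by probabilistic means at a fixed value of the coupling constant. We show that, at small coupling, the expansion determines the construction.

\subsubsection{The classical background}
Let $(\Sigma,g)$ be a compact connected oriented Riemannian surface. Its boundary $\partial\Sigma\subset\Sigma$ is smooth and may be empty. To treat bulk and boundary together, let $k$ be the function equal to $1$ in the interior and to $\frac12$ on $\partial\Sigma$. We write $|z-z'|$ for the Riemannian distance. We fix the following data:
\begin{itemize}
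\item a finite set $P\subset\Sigma$ of marked points, with orders $a_p>-1$ such that
\[
\chi(\Sigma,\mathbf a):=\chi(\Sigma)+\sum_{p\in P}k(p)a_p<0;
\]
\item a continuous function $\Lambda>0$ on $\Sigma$;
\item a continuous function $\sigma$ on $\partial\Sigma\setminus P$ which, on each connected component, either vanishes or lies between two positive constants.
\end{itemize}
There is then a unique metric $e^{\phi_*}g$ with scalar curvature $-\Lambda$, geodesic curvature $-\sigma$ and angle $2\pi k(p)(1+a_p)$ at each $p$. The function $\phi_*-2\sum_pa_p\log|\cdot-p|$ is bounded; see \cite{Tro} and \cite[Section 2]{Cer}. Let $R_g$ and $K_g$ be the scalar and geodesic curvatures of $g$, and introduce the measures
\[
\mathsf K=\frac{R_g}{4\pi}\dd v_g+\frac{K_g}{2\pi}\dd l_g,\qquad
\nu_0=\frac{\Lambda}{2\pi}\dd v_g+\frac{2\sigma}{\pi}\dd l_g,\qquad
\fm_0=-2\mathsf K-2\sum_pk(p)a_p\delta_p .
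\]
The field $\phi_*$ is the critical point of the Liouville action
\[
\tfrac12\cE(\phi)+\int e^{k\phi}\dd\nu_0-\int\phi\dd\fm_0,\qquad \cE(\phi):=\frac1{2\pi}\int_\Sigma|\nabla\phi|^2\dd v_g .
\]
We denote by $S_*$ the critical value, with the self-energies of the marked points removed. It is written out in Lemma~\ref{lem:reduce}.

\subsubsection{Correlation functions}
Let $X$ be the Gaussian free field on $\Sigma$ with Neumann boundary conditions, and let $X_\rho$ denote its averages on circles or half-circles of radius $\rho$. Fix real numbers $(\lambda_p)_{p\in P}$ and a bounded measurable function $J:\Sigma\to\R$. Put
\[
Q=\frac2\gamma+\frac\gamma2,\qquad \alpha_p=-\frac{2a_p}{\gamma}+\gamma\lambda_p,\qquad \Phi=X+c .
\]
The correlation function with weights $\alpha_p$, source $J$ and cosmological constants $\Lambda/\gamma^2$ and $\sigma/\gamma^2$ is \cite{DKRV,DRV,GRV,HRV,Wu}
\begin{multline}\label{eq:def}
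\cC(\gamma):=\lim_{\rho\to0}\int_\R\E\Big[\prod_p\rho^{k(p)\alpha_p^2/2}e^{k(p)\alpha_p\Phi_\rho(p)}\\
\times\exp\Big(\gamma\int J\Phi\dd v_g-Q\int\Phi\dd\mathsf K-\frac1{\gamma^2}\int\rho^{k\gamma^2/2}e^{k\gamma\Phi_\rho}\dd\nu_0\Big)\Big]\dd c .
\end{multline}
We have left out a determinant that does not depend on $\gamma$. The Seiberg bounds hold for small $\gamma$, so the limit exists and is positive. The value $a_p=0$ is allowed, which covers light insertions such as the degenerate field of weight $-\gamma/2$.

\subsubsection{From the semi-classical limit to the full series}
Laplace's method suggests that
\begin{equation}\label{eq:formal}
\cC(\gamma)\sim e^{-S_*/\gamma^2}\big(f_0+f_1\gamma^2+f_2\gamma^4+\cdots\big).
\end{equation}
The leading term was established by Lacoin, Rhodes and Vargas on the sphere \cite{LRV2} (see also \cite{LRV1}). Cercl\'e \cite{Cer} obtained it for surfaces with boundary and variable curvatures, and that work is our starting point.

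The full series is the object of the geometric approach to Liouville theory. Takhtajan and Teo \cite{TT} define the partition function of a closed surface by Feynman rules around the hyperbolic metric, and prove the Ward identities at every order. They name as their ultimate aim a definition at positive values of the coupling.

Such series are not expected to converge. For the three-point function on the sphere, Benjamin, Collier, Maloney and Meruliya \cite{BCMM} studied the Borel transform and related its singularities to the complex solutions of \cite{HMW}. Their analysis rests on the DOZZ formula. An asymptotic expansion on the real axis cannot decide whether the series determines the theory, since it does not see terms like $e^{-1/\gamma^2}$. For polynomial interactions this question was settled by proving Borel summability \cite{EMS,MS}. We know of no such result for Liouville correlation functions that lack an explicit formula.

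\subsection{Main results}

\subsubsection{Borel summability}
Throughout the paper we write $\hbar=\gamma^2$ and $x=\gamma^{-2}$.

\begin{theorem}\label{thm:main}
There are constants $R,C>0$ and real numbers $f_0>0,f_1,f_2,\dots$ with the following properties.
\begin{enumerate}
\item The function $x\mapsto e^{xS_*}\cC(x^{-1/2})$ extends from $(R,\infty)$ to a holomorphic function $\widehat\cC$ on $\{\re x>R\}$. On this half-plane,
\begin{equation}\label{eq:sokal}
\Big|\widehat\cC(x)-\sum_{j<m}f_jx^{-j}\Big|\le C^{m+1}\,m!\,|x|^{-m}\qquad\text{for all }m\ge0 .
\end{equation}
\item The series $\cB(t)=\sum_jf_jt^j/j!$ converges near $0$. It continues analytically to $\{\dist(t,\R_+)<1/C\}$, where $|\cB(t)|\le Ce^{R|t|}$, and
\begin{equation}\label{eq:borel}
\cC(\gamma)=\frac{e^{-S_*/\gamma^2}}{\gamma^2}\int_0^\infty e^{-t/\gamma^2}\,\cB(t)\dd t\qquad\text{for }0<\gamma<R^{-1/2}.
\end{equation}
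\end{enumerate}
\end{theorem}

Thus the probabilistic theory carries no non-perturbative correction to the Borel sum of its loop expansion. The $f_j$ are obtained as limits of the coefficients given by Laplace's method for a finite-dimensional regularization of \eqref{eq:def}. The constants depend on $J$ only through a bound on $\|J\|_\infty$. Hence, for small $\gamma$, perturbation theory determines the Laplace transform of the Liouville field near the origin, and with it the law of the field.

\subsubsection{Complex central charge and free energy}
The central charge is $1+6Q^2=13+24x+\frac3{2x}$. Theorem~\ref{thm:main} therefore defines the correlation functions, on any surface, for every central charge with large enough real part.

\begin{corollary}\label{cor:free}
After increasing $R$, the function $\widehat\cC$ has no zero in $\{\re x>R\}$, and $\widehat\cC(x)\to f_0$ as $|x|\to\infty$ in this half-plane. The free energy $\log\widehat\cC$ is the Borel sum of the formal series $\log\sum_jf_jx^{-j}$.
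\end{corollary}

We do not compute $R$, so \eqref{eq:borel} is not claimed for all $\gamma\in(0,2)$. We do not locate the singularities of $\cB$ off the positive axis, and we do not compare our regularization graph by graph with that of \cite{TT}.

\subsubsection{Method}
There are two obvious ways to make $\gamma$ complex, and both fail. If $X$ is kept real, the chaos becomes a complex distribution and nothing bounds its exponential. If $\gamma X$ is kept real, the free field has complex variance and its law has infinite total variation. Moreover, summability requires estimates up to the line $\re x=R$, on which the weight is almost purely oscillatory.

We use the second way for finitely many averages of the field, and the first way for the rest. In Section~\ref{sec:fluct} we introduce dyadic cells and estimate the complex chaos in one cell. In Section~\ref{sec:tree} we expand $\cC$ over finite trees of cells. In each term the exponential involves only finitely many averages, and the remaining part of the field enters polynomially. Each term is then a Laplace integral with a convex phase. In Section~\ref{sec:contour} we deform its contour, at a cost per variable that stays bounded as $|\im x|\to\infty$. Section~\ref{sec:proof} sums the terms.

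The tree expansion is in the spirit of the phase cell expansions of \cite{GJ,BF}. Deforming a Laplace integral along the gradient of its phase is classical in fixed dimension \cite{Pham}; what we need is control of the dependence on the dimension.

\section{Fluctuations around the classical metric}\label{sec:fluct}

This section removes the classical action from \eqref{eq:def} and sets up the regularization used afterwards. The letter $C$ denotes large constants that depend only on the data fixed in the introduction and may change from line to line.

\subsection{The reduced correlation function}

Let $\nu=e^{k\phi_*}\nu_0$, with total mass $|\nu|$. The weak form of the Liouville equation is
\begin{equation}\label{eq:EL}
\cE(\phi_*,h)+\int kh\dd\nu=\int h\dd\fm_0\qquad\text{for smooth }h.
\end{equation}
In particular $\kappa:=\int k\dd\nu=-2\chi(\Sigma,\mathbf a)$. We put $\bar h:=\kappa^{-1}\int kh\dd\nu$. Since $c$ is distributed according to Lebesgue measure, we are free to normalize $X$ by $\bar X=0$. Let $G$ be the resulting covariance and $W(z)=\lim_{\rho\to0}\big(\Var X_\rho(z)+k(z)^{-1}\log\rho\big)$. Let $r_\partial$ be the distance to $\partial\Sigma$, with $r_\partial=1$ if $\Sigma$ is closed. Doubling the surface gives the standard estimate
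\begin{equation}\label{eq:green}
G(z,z')=-\log|z-z'|-\log\big(|z-z'|+r_\partial(z)+r_\partial(z')\big)+O(1).
\end{equation}

For measures $\fm,\fm'$ we write $G\fm=\int G(\cdot,z)\dd\fm(z)$ and $G(\fm,\fm')=\int G\fm\dd\fm'$, where $G(p,p)$ is read as $W(p)$. Set
\[
\fm_1=\sum_pk(p)\lambda_p\delta_p-\tfrac12\mathsf K+J\dd v_g,\qquad\theta=\fm_1(\Sigma),\qquad\omega=G\fm_1+\tfrac k2W .
\]
By \eqref{eq:green},
\begin{equation}\label{eq:omega}
\omega(z)=-\sum_p\lambda_p\log|z-p|-\tfrac12\one_{z\notin\partial\Sigma}\log r_\partial(z)+O(1).
\end{equation}
By \eqref{eq:EL}, the difference $c_*:=\phi_*-G\fm_0$ is a constant.

\begin{lemma}\label{lem:reduce}
Let $S_*=|\nu|-\kappa c_*-\frac12G(\fm_0,\fm_0)$. For small $\gamma>0$,
\[
\cC(\gamma)=\sqrt{2\pi}\,\exp\Big(-xS_*+G(\fm_0,\fm_1)+\theta c_*+\tfrac\hbar2G(\fm_1,\fm_1)\Big)F(x),
\]
where
\begin{equation}\label{eq:F}
F(x):=\sqrt{\frac x{2\pi}}\int_\R e^{\theta c}\,\E\big[e^{-x(M-|\nu|-\kappa c)}\big]\dd c,\qquad M:=\int e^{k(c+\hbar\omega)}\wick{e^{k\gamma X}}\dd\nu .
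\end{equation}
\end{lemma}

\begin{proof}
The terms of \eqref{eq:def} that are linear in $\Phi$ add up to $\int\Phi\dd(\gamma^{-1}\fm_0+\gamma\fm_1)$. As in \cite{DKRV}, Girsanov's theorem replaces them by the factor
\[
\exp\Big((x\kappa+\theta)\gamma c+\tfrac x2G(\fm_0+\hbar\fm_1,\fm_0+\hbar\fm_1)\Big)
\]
and shifts $\gamma X$ by $G\fm_0+\hbar G\fm_1$. It remains to take $\gamma c-c_*$ as the new variable $c$.
\end{proof}

From now on $\phi$ denotes the fluctuation field $c+\gamma X$.

\subsection{Dyadic cells}

\subsubsection{Cells and sites}
Take a smooth triangulation of $\Sigma$ whose vertices include $P$ and whose triangles have at most one edge on $\partial\Sigma$. Cut each triangle into three quadrilaterals, called the \emph{roots}, and identify each root with $[0,1]^2$ by a bi-Lipschitz map. A \emph{cell} $B$ of level $j(B)=j$ is a dyadic square of side $r_B=2^{-j}$ in a root. It has four children. We write $\cE_B(h)=\frac1{2\pi}\int_B|\nabla h|^2\dd v_g$, also for complex $h$.

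A cell $B$ has one or two \emph{sites}. Its interior is a site, and so is $B\cap\partial\Sigma$ when this set has positive $\nu$-measure, in which case it is a side of $B$. Up to null sets, each site is the disjoint union of four or two sites of the next level, its children. On a site $s$ the function $k$ takes a constant value $k_s$. We put $\nu_s=\nu|_s/\nu(s)$ and $h_s=\int h\dd\nu_s$. Finally, let $\beta_B(h)$ be the maximum of $|h_s-h_{s'}|$ over all sites $s,s'$ of $B$ and of its children.

\begin{lemma}\label{lem:cells}
There are $\vartheta\in(0,1)$ and $b\in(1,2)$ such that, for every site $s$ of every cell $B$:
\begin{enumerate}
\item $1-\vartheta\le\nu(s')/\nu(s)\le\vartheta$ for each child $s'$ of $s$;
\item $\int\exp\big(|h-h_s|^2/C\cE_B(h)\big)\dd\nu_s\le C$, and likewise $\int_\Sigma\exp\big(|h-\bar h|^2/C\cE(h)\big)\dd\nu\le C$;
\item $\beta_B(h)\le Cr_B\big(v_g(B)^{-1}\int_B|\nabla h|^b\dd v_g\big)^{1/b}\le C\cE_B(h)^{1/2}$;
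\item some $h\in H^1(\Sigma)$ vanishing outside $B$ has $\cE(h)\le C$, $h_s=1$, and zero average on the other site of $B$, if there is one.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale $B$ to the unit square. The density of $\nu_s$ is comparable to $1$, unless a corner of $B$ is a marked point $p$. In that case it is comparable to $(|z-p|/r_B)^{2k_sa_p}$. Since $a_p>-1$, these densities are uniformly bounded in $L^q$ for some $q>1$, and bounded below away from the corners. This gives (1).

By H\"older's inequality, (2) and (3) follow from the Moser--Trudinger and Sobolev--Poincar\'e inequalities on the square and from their trace versions, with $b$ close to $2$. The global form of (2) follows by summing over the roots and using Poincar\'e's inequality on $\Sigma$.

For (4), use a bump function in the middle of the square for the bulk site. For the boundary site, use a bump at the middle of that side and subtract a bounded multiple of the first one.
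\end{proof}

Only a limited number of cells can carry a large oscillation. This is a variant of the weak-type estimates for Haar coefficients in \cite{CDPX}. Put $\beta_0=\frac12\log(1/\vartheta)$ and $\beta'_B=\beta_B\one_{\beta_B>\beta_0}$.

\begin{lemma}\label{lem:osc}
For every $h\in H^1(\Sigma)$ we have $\sum_B\beta'_B(h)\le C\cE(h)$, the sum being over all cells.
\end{lemma}

\begin{proof}
Let $h^*$ be the $b$-th root of the dyadic maximal function of $|\nabla h|^b$. Doob's inequality in $L^{2/b}$ gives $\int(h^*)^2\dd v_g\le C\cE(h)$. Since $\beta_B\le Cr_B\inf_Bh^*$, the sum is at most
\[
C\int_\Sigma\sum_{j\ge0}2^jh^*\,\one_{2^j\le Ch^*}\dd v_g\le C\int_\Sigma(h^*)^2\dd v_g .\qedhere
\]
\end{proof}

\subsubsection{Renormalization constants}
For a site $s$ we set $d_s:=\frac12k_s\Var X_s-\omega_s$.

\begin{lemma}\label{lem:logs}
For every site $s$ of a cell $B$,
\begin{gather}
\iint e^{|G-\Var X_s|/C}\dd\nu_s\dd\nu_s\le C,\qquad\int e^{|\omega-\omega_s|/C}\dd\nu_s\le C,\label{eq:bmo}\\
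d_s=-\tfrac12\log r_B+\sum_p\lambda_p\log\big(r_B+\dist(B,p)\big)+O(1).\label{eq:ds}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:green}, on $B\times B$ the kernel $G$ differs from the constant $-\log r_B-\log(r_B+\inf_Br_\partial)$ by at most $C+2\log^+(r_B/|z-z'|)$. On $B$, the function $\log|z-p|$ differs from $\log(r_B+\dist(B,p))$ by at most $C+\log^+(r_B/|z-p|)$. The same holds for $\log r_\partial$ on a bulk site. These errors are exponentially integrable for the rescaled Lebesgue measure, hence for $\nu_s$ by H\"older's inequality. Both claims now follow from \eqref{eq:omega}. For a bulk site the terms in $r_\partial$ cancel in $d_s$.
\end{proof}

\subsection{Regularization and complex chaos}

Fix a cut-off level $N$. For a site $s$ of level at most $N$ define
\[
m_s:=\nu(s)\,e^{k_s(\phi_s-\hbar d_s)},\qquad M_s:=\sum_{\alpha\subset s}m_\alpha,
\]
where $\alpha$ runs over sites of level $N$. For real $\gamma$ we have $m_s=\nu(s)e^{k_s(c+\hbar\omega_s)}\wick{e^{k_s\gamma X_s}}$. Let $M^N$ be the sum of $m_\alpha$ over all sites of level $N$, and let $F_N$ be given by \eqref{eq:F} with $M^N$ in place of $M$. No constant below depends on $N$.

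The relative error $M_s/m_s-1$ equals
\[
\Delta_s(\phi,\hbar):=\sum_{\alpha\subset s}\nu_s(\alpha)\exp\big(k_s(\phi_\alpha-\phi_s)-k_s\hbar(d_\alpha-d_s)\big)-1,
\]
and this formula makes sense for complex $\phi$ and $\hbar$. The next estimate expresses the familiar fact that complex chaos with a small parameter is a distribution of small negative regularity \cite{LRV0,JSW}.

\begin{proposition}\label{prop:chaos}
There are $\gamma_1\in(0,1)$ and non-negative functions $\Xi_s$ of $(X_\alpha)_\alpha$, with $\E\,\Xi_s\le C$, such that the following holds. For every site $s$ of a cell $B$, every complex $|\gamma|\le\gamma_1$ and every complex $h\in H^1(B)$,
\[
|\Delta_s(\gamma X+h,\gamma^2)|\le\Xi_s\,\big(|\gamma|^2+\cE_B(h)\big)\,e^{C\cE_B(h)} .
\]
\end{proposition}

\begin{proof}
Let $j=j(B)$ and write $k$ for $k_s$. Norms refer to $\nu_s$, and $P_i$ is the conditional expectation on the sites of level $i$. Let $\mu_\gamma$ be the function on $s$ equal to $\exp(k\gamma(X_\alpha-X_s)-k\gamma^2(d_\alpha-d_s))$ on $\alpha$. Put $f_i=\exp(k(P_ih-h_s))$, so that $f_j=1$. Then
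\[
1+\Delta_s(\gamma X+h,\gamma^2)=\int P_j\mu_\gamma\dd\nu_s+\sum_{i=j+1}^N\int(f_i-f_{i-1})\,P_i\mu_\gamma\dd\nu_s .
\]
Lemma~\ref{lem:cells} gives $\|P_ih-P_{i-1}h\|_4^4\le C\vartheta^{i-j}\cE_B(h)^2$ and, with Jensen's inequality, $\|f_i\|_4\le Ce^{C\cE_B(h)}$. Therefore
\begin{equation}\label{eq:crudeDelta}
|\Delta_s|\le C\,\Xi(\gamma)\,e^{C\cE_B(h)},\qquad\Xi(\gamma):=1+\sum_{i=j}^N\vartheta^{(i-j)/4}\|P_i\mu_\gamma\|_2 .
\end{equation}

Let $\tilde G=G-\Var X_s$ and $\tilde\omega=\omega-\omega_s$, with subscripts denoting averages. On $\alpha$ we have
\[
\mu_\gamma=e^{\gamma^2(k\tilde\omega_\alpha-k^2\tilde G_{\alpha s})}\wick{e^{k\gamma(X_\alpha-X_s)}},
\]
and the covariance of $X_\alpha-X_s$ with $X_{\alpha'}-X_s$ is $\tilde G_{\alpha\alpha'}-\tilde G_{\alpha s}-\tilde G_{s\alpha'}$. By \eqref{eq:bmo} and Jensen's inequality it follows that
\[
\big|\E[\mu_\gamma(z)\overline{\mu_\gamma(z')}]\big|\le e^{|\gamma|^2\Psi(z,z')}\quad\text{with}\quad\iint e^{\Psi/C}\dd\nu_s\dd\nu_s\le C .
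\]
Now $\E\|P_i\mu_\gamma\|_2^2$ is the integral of $\E[\mu_\gamma(z)\overline{\mu_\gamma(z')}]$ against a probability measure whose density with respect to $\nu_s\otimes\nu_s$ is at most $C^{i-j}$. By Jensen's inequality for that measure, it is at most $e^{C|\gamma|^2(1+i-j)}$ when $\gamma$ is small. Thus $\E\,\Xi(\gamma)\le C$ for $|\gamma|\le2\gamma_1$ if $\gamma_1$ is small. Since $\Xi$ is subharmonic in $\gamma$, the variable $\Xi^*=\sup_{|\gamma|\le\gamma_1}\Xi(\gamma)$ also has expectation at most $C$.

If $\cE_B(h)\ge1$, the claim follows from \eqref{eq:crudeDelta}. Otherwise, consider the entire function $t\mapsto\Delta_s(t(\gamma X+h),t^2\gamma^2)$. It vanishes to second order at $0$, because $\sum_\alpha\nu_s(\alpha)(\phi_\alpha-\phi_s)=0$. It is bounded by $C\Xi^*$ on the disc of radius $\min(\gamma_1/|\gamma|,\cE_B(h)^{-1/2})\ge1$. Schwarz's lemma at $t=1$ gives the claim with $\Xi_s=C\Xi^*$.
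\end{proof}

\section{A tree expansion of the correlation functions}\label{sec:tree}

We now write $F_N$ as a sum of finite-dimensional integrals, indexed by trees of cells. The expansion depends on an integer $L\ge1$, which will be taken large at the end. The constants $C$ never depend on $L$.

\subsection{The expansion}

Let $T(y)=\sum_{i<L}y^i/i!$. For a cell $B$, let $m_B$ and $M_B$ be the sums of $m_s$ and $M_s$ over its sites. Define
\[
Y_B:=-x(M_B-m_B)=-x\sum_sm_s\Delta_s,\qquad A_B:=e^{-xm_B}T(Y_B),\qquad D_B:=\prod_{B'}A_{B'}-A_B,
\]
where $B'$ always runs over the children of $B$. Thus $A_B$ is a Taylor approximation of $e^{-xM_B}$, and it is exact at level $N$.

A \emph{tree} is a set $\cT$ of cells of level less than $N$, possibly empty, that contains all ancestors of its elements. We associate with it three families of cells:
\begin{itemize}
\item the \emph{leaves} $\cL$, which are the cells of $\cT$ with no child in $\cT$;
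\item the \emph{pieces} $\cP$, which are the cells outside $\cT$ that are roots or children of cells of $\cT$;
\item the set $\cU$ of pieces that are not children of leaves.
\end{itemize}
Both $\cP$ and $\cL\cup\cU$ are partitions of $\Sigma$.

\begin{lemma}\label{lem:expand}
We have $e^{-xM^N}=\sum_\cT\prod_{B\in\cL}D_B\prod_{B\in\cU}A_B$. Moreover, with $\varpi=\delta_0+L(1-\tau)^{L-1}\dd\tau$,
\[
D_B=\int_{[0,1]}\exp\Big(-x(1-\tau)m_B-x\tau\sum_{B'}m_{B'}\Big)P_{B,\tau}\,\varpi(\mathrm d\tau).
\]
Here $P_{B,\tau}$ is a polynomial in $Y_B$ and the $Y_{B'}$. For all complex values of these variables,
\[
|P_{B,\tau}|\le Z_B^L(1+Z_B)^{4L},\qquad Z_B:=|Y_B|+2\sum_{B'}|Y_{B'}| .
\]
\end{lemma}

\begin{proof}
Put $O_B=e^{-xM_B}-A_B$. Since $e^{-xM_B}=\prod_{B'}(A_{B'}+O_{B'})$, we have
\[
O_B=D_B+\sum_{I\ne\emptyset}\ \prod_{B'\in I}O_{B'}\prod_{B'\notin I}A_{B'},
\]
where $I$ runs over sets of children. Iterating down to level $N$, where $O_B=0$, gives the first identity.

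Let $y=Y_B-\sum Y_{B'}=-x(\sum m_{B'}-m_B)$, so that $D_B=e^{-xm_B}\big(e^y\prod T(Y_{B'})-T(Y_B)\big)$. Taylor's formula for $e^y$ gives the second identity, with
\[
P_{B,0}=T(y)\prod T(Y_{B'})-T\Big(y+\sum Y_{B'}\Big),\qquad P_{B,\tau}=\frac{y^L}{L!}\prod T(Y_{B'})\quad(\tau>0).
\]
As polynomials in $y$ and the $Y_{B'}$, both contain only monomials of degree between $L$ and $5L$. Their coefficients are dominated by those of $\exp(y+\sum Y_{B'})$, and $|y|+\sum|Y_{B'}|\le Z_B$.
\end{proof}

Fix a tree $\cT$ and parameters $(\tau_B)_{B\in\cL}$, and let
\[
\Pi:=\prod_{B\in\cL}P_{B,\tau_B}\prod_{B\in\cU}T(Y_B).
\]
For $B\in\cU$ put $Z_B=|Y_B|$ and $t_B=1$. For any choice of numbers $t_B\in(0,1]$, $B\in\cL$, we get
\begin{equation}\label{eq:Pi}
|\Pi|\le\prod_{B\in\cL\cup\cU}t_B^L\,(1+Z_B/t_B)^{5L}.
\end{equation}

\subsection{Finite-dimensional integrals}

\subsubsection{The Gaussian part}
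Let $\cS$ be the set of sites of the pieces and $n=|\cS|$, so that $|\cT|\le n\le C(1+|\cT|)$. For $w\in\C^\cS$, let $h_w$ be the function of least energy with averages $(h_w)_s=w_s$, $s\in\cS$. It depends linearly on $w$. We write $\bar w$ for the mean of $h_w$ (this bar is not a conjugation), and $w_s=(h_w)_s$ also when $s$ is a site of a leaf. These are convex combinations of the coordinates of $w$. Put
\[
[w]^2:=\cE(h_w),\qquad\|w\|^2:=[w]^2+|\bar w|^2 .
\]
For real $u$ we write $\cQ(u)=[u]^2=\langle u,\mathbf Qu\rangle$, and we extend $\cQ$ complex bilinearly. Fix $s_0\in\cS$. Then $\cQ$ is the inverse of the covariance of $(X_s-X_{s_0})_{s\ne s_0}$, and we call $\cD$ the determinant of this covariance. We regard $d=(d_s)_{s\in\cS}$ as a vector.

\begin{lemma}\label{lem:gauss}
We have $\cQ(u)\le C\sum_su_s^2$, $\ \cQ(d)+|\bar d|\le Cn$ and $\cD\le C^n$.
\end{lemma}

\begin{proof}
The first bound follows by adding the functions of Lemma~\ref{lem:cells}(4). The bound on $\bar d$ follows from \eqref{eq:ds}, since pieces have level at most $n$.

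To bound $\cQ(d)$, consider the $1$-Lipschitz function $\varrho(z)=\min_{B\in\cP}(r_B+\dist(z,B))$ and set
\[
h=-\tfrac12\log\varrho+\sum_p\lambda_p\log(\varrho+|\cdot-p|).
\]
If $2^{-i-1}<\varrho(z)\le2^{-i}$, then $z$ is within distance $2^{-i}$ of a cell of level $i$ in $\cT\cup\cP$. Hence $\cE(h)\le C\int\varrho^{-2}\dd v_g\le C|\cT\cup\cP|\le Cn$. On a piece $B$ we have $\min(r_B,\dist(z,\Sigma\setminus B))\le\varrho(z)\le r_B$. So $\log(r_B/\varrho)$ has bounded average on each site of $B$, and \eqref{eq:ds} gives $|h_s-d_s|\le C$ for $s\in\cS$. The first bound now yields $\cQ(d)\le2\cE(h)+Cn\le Cn$.

For $\cD$ we change coordinates, going up the tree. The values on the children $s'$ of a site $s$ are replaced by their $\nu$-average $w_s$ and by all but one of the differences $w_{s'}-w_s$. The Jacobian of this step is one of the ratios $\nu(s')/\nu(s)$. At the end we keep one root value, and its differences with the other root values. The total Jacobian is at least $C^{-n}$. Each of the $n-1$ new differences has variance at most $C$ under $X$, by Lemma~\ref{lem:cells}(2) and (3). Hadamard's inequality concludes the proof.
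\end{proof}

Only the averages of $X$ at level $N$ matter. We may therefore replace $X$ by a standard Gaussian vector in the Euclidean space $(\cH,\cE)$ of functions with $\bar h=0$ that have least energy given their averages at level $N$. This space is the orthogonal sum of $\cH^\parallel=\{h_u:\bar u=0\}$, of dimension $n-1$, and of the subspace $\cH^\perp$ of functions with zero averages on $\cS$. Write $X=X^\parallel+X^\perp$.

For real $\gamma$, under $\sqrt{x/2\pi}\dd c\otimes\mathbb P$, the vector $w=(\phi_s)_{s\in\cS}$ has density $(x/2\pi)^{n/2}\cD^{-1/2}e^{-x\cQ(w)/2}$. Given $w$, we have $c=\bar w$ and $\phi=h_w+\gamma X^\perp$.

\subsubsection{Phase and amplitude}
Give the weight $\pi_s=1$ to the sites of cells in $\cU$. For a leaf $B$, give the weight $\pi_s=1-\tau_B$ to its sites and $\pi_s=\tau_B$ to those of its children. Sums involving $\pi_s$ run over all these sites. Define
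\[
S(w):=\tfrac12\cQ(w)+\sum_s\pi_s\nu(s)\big(e^{k_sw_s}-1-k_sw_s\big),\qquad\sM(u):=\sum_s\pi_s\nu(s)e^{k_su_s}.
\]
Note that $\sum\pi_s\nu(s)=|\nu|$ and $\sum\pi_s\nu(s)k_sw_s=\kappa\bar w$.

Now translate the vector of averages by $\hbar d$, so that $\phi=h_w+\hbar h_d+\gamma X^\perp$. Then $m_s=\nu(s)e^{k_sw_s+\hbar b_s}$ with $b_s=k_s((h_d)_s-d_s)$. The number $b_s$ vanishes on $\cS$, and it is bounded on the sites of leaves by \eqref{eq:ds}. Lemma~\ref{lem:expand} gives, for large real $x$,
\begin{equation}\label{eq:sum}
F_N(x)=\sum_\cT\int I(x)\prod_{B\in\cL}\varpi(\mathrm d\tau_B),\qquad I(x):=\Big(\frac x{2\pi}\Big)^{n/2}\cD^{-1/2}\int_{\R^\cS}e^{-xS(w)}\cA(w,\gamma)\dd w .
\end{equation}
Absolute convergence is checked in Subsection~\ref{sub:contour}. The amplitude is
\begin{equation}\label{eq:amp}
\cA(w,\gamma):=\exp\Big(-\cQ(w,d)-\tfrac\hbar2\cQ(d)+\theta\bar w+(\kappa+\theta\hbar)\bar d-\sum_s\pi_s\nu(s)e^{k_sw_s}\frac{e^{\hbar b_s}-1}\hbar\Big)\,\E[\Pi],
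\end{equation}
where the expectation is over $X^\perp$. This formula makes sense for complex $w$ and complex $\gamma\ne0$, with $X^\perp$ still real. The function $\cA$ is even in $\gamma$, and becomes entire in $(w,\gamma)$ after multiplication by a power of $\gamma$. By Lemma~\ref{lem:gauss}, for $|\gamma|\le1$ the exponential factor in \eqref{eq:amp} is bounded by
\begin{equation}\label{eq:pref}
\exp\big(C(n+[w]^2+|\bar w|+\sM(\re w))\big).
\end{equation}

\subsection{Bounds on the amplitude}

The following statement makes the sum over trees converge.

\begin{proposition}\label{prop:amp}
There is a constant $C$ with the following property. For every $L\ge1$ and $\eps\in(0,1)$ there is $C'=C'(L,\eps)$ such that, for complex $\gamma$ with $|x|\ge C'$,
\begin{align}
|\cA(w,\gamma)|&\le e^{Cn-L|\cT|/C}\exp\big(\eps|x|\sM(\re w)+C'[w]^2+C|\bar w|\big)&&\text{for all }w,\label{eq:large}\\
|\cA(w,\gamma)|&\le C'e^{Cn-L|\cT|/C}\exp\big(\eps|x|[w]^2\big)&&\text{for }\|w\|\le1 .\label{eq:small}
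\end{align}
\end{proposition}

We need two lemmas. The first says that a large tree must have many leaves, or very light leaves, or else a large energy or mass. For real $u$ and any cell $B$, put
\[
\sm_B=\sum_{s\text{ site of }B}\nu(s)e^{k_s(h_u)_s},\qquad\mu_B=|x|\,\sm_B .
\]
By Jensen's inequality, $\sum_{B\in\cL\cup\cU}\sm_B\le\sM(u)$.

\begin{lemma}\label{lem:count}
For every $K\ge1$,
\[
|\cT|\le C\Big(\sum_{B\in\cL}\big(1+\log^+(K/\mu_B)\big)+\cQ(u)+\frac{|x|\sM(u)}K\Big).
\]
\end{lemma}

\begin{proof}
Call $B$ light if $\mu_B\le K$ and heavy otherwise, and let $\ell(B)=\log^+(K/\mu_B)$. A child satisfies $\mu_{B'}\le\vartheta e^{\beta_B}\mu_B\le e^{\beta'_B-\beta_0}\mu_B$, where the oscillations are those of $h_u$. Hence
\[
\ell(B')\ge\ell(B)+\beta_0\one_{B\text{ light}}-\beta'_B .
\]
Split $\cT$ into disjoint descending paths, each ending at a leaf, and sum along these paths. By Lemma~\ref{lem:osc}, the number of light cells in $\cT\setminus\cL$ is at most $C\sum_{B\in\cL}\ell(B)+C\cQ(u)$.

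Consider now the heavy cells of $\cT\setminus\cL$. At most $|\cL|$ of them have two or more children in $\cT$, and at most $C\cQ(u)$ of them have $\beta_B>\beta_0$. Each of the others has three children in $\cU$, whose $\mu$'s add up to at least $(1-\vartheta)e^{-\beta_0}K$. So there are at most $C|x|\sM(u)/K$ of those.
\end{proof}

The second lemma decouples the cells. It requires no information on the covariance of $X^\perp$.

\begin{lemma}\label{lem:decouple}
Let $f\ge0$ be continuous on $\cH^\perp$. Let $\Xi$ be an integrable function of $X$ such that, almost surely, $f(y)\le\exp\big(\Xi+\frac12\cE(y-X)\big)$ for all $y\in\cH^\perp$. Then $\E f(X^\perp)\le\exp(\E\,\Xi+n/2)$.
\end{lemma}

\begin{proof}
We use the dual form of Talagrand's transport inequality \cite{Tal,BG}: if $Y$ is a standard Gaussian vector, $\Theta(Y)$ is integrable and $\log f(y)\le\Theta(y')+\frac12|y-y'|^2$ for all $y,y'$, then $\E f(Y)\le e^{\E\Theta(Y)}$. Here $\cE(y-X)=\cE(y-X^\perp)+\cE(X^\parallel)$. Averaging the logarithm of the hypothesis over $X^\parallel$ shows that $\Theta=\E[\Xi\mid X^\perp]+(n-1)/2$ is admissible.
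\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
Let $u=\re w$. We bound $\Pi$ at an arbitrary value $y$ of $X^\perp$. Write the field as $\phi=\gamma X+h_w+\hbar h_d+\gamma(y-X)$, and for $B\in\cL\cup\cU$ put
\[
e_B:=|\hbar|+\cE_B(h_w)+|\hbar|^2\cE_B(h_d)+|\hbar|\cE_B(y-X).
\]
These cells are disjoint, so Lemma~\ref{lem:gauss} gives
\begin{equation}\label{eq:eB}
\sum_Be_B\le[w]^2+C|\hbar|n+|\hbar|\cE(y-X).
\end{equation}
The children of a leaf satisfy $\sm_{B'}\le e^{\beta_B(h_u)}\sm_B\le Ce^{Ce_B}\sm_B$. By Proposition~\ref{prop:chaos} we therefore have
\begin{equation}\label{eq:ZB}
Z_B\le\Xi_B\,|x|\,\sm_B\,e_B\,e^{Ce_B},
\end{equation}
where $\Xi_B$ depends only on $X$ and $\E\,\Xi_B\le C$. Let $\zeta\in(0,\frac14)$, and let $C'$ denote constants depending on $L$ and $\zeta$. The inequality $\log(1+t)\le3t^{1/3}$ and the arithmetic-geometric mean inequality give
\begin{equation}\label{eq:amgm}
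(1+\xi_1\xi_2\xi_3)^{5L}\le\exp\big(\xi_1+\zeta\xi_2+(5L)^3\xi_3/\zeta\big)\qquad(\xi_1,\xi_2,\xi_3\ge0).
\end{equation}

\emph{General $w$.} Take $t_B=\zeta\min(1,\mu_B)$ on the leaves. Apply \eqref{eq:amgm} with $(\xi_1,\xi_2,\xi_3)=(\Xi_B,1+\mu_B,e_B/\zeta)$. Then \eqref{eq:Pi} and \eqref{eq:ZB} yield
\[
|\Pi|\le\Big(\prod_{B\in\cL}t_B^L\Big)\exp\Big(\sum_B\Xi_B+n+\zeta|x|\sM(u)+C'\sum_Be_B\Big).
\]
If $C'|\hbar|\le\frac12$, then \eqref{eq:eB} and Lemma~\ref{lem:decouple} give
\[
\E|\Pi|\le\Big(\prod_{B\in\cL}t_B^L\Big)\exp\big(Cn+\zeta|x|\sM(u)+C'[w]^2\big).
\]
With $K=e^{-1}/\zeta$ we have $t_B\le\exp(-1-\log^+(K/\mu_B))$. By Lemma~\ref{lem:count},
\[
\prod_{B\in\cL}t_B^L\le\exp\big(-L|\cT|/C+L\cQ(u)+3L\zeta|x|\sM(u)\big).
\]
Choose $\zeta=\eps/(5L)$ and use \eqref{eq:pref}. This proves \eqref{eq:large} for $|x|$ large.

\emph{Small $w$.} If $\|w\|\le1$, Lemma~\ref{lem:cells} gives $\sM(u)\le C$ and $\sm_B\le C\nu(B)^{1/2}\le C\vartheta^{j(B)/2}$. Take $t_B=\min(1,\sm_B^{1/2})$ on the leaves, and apply \eqref{eq:amgm} with $(\xi_1,\xi_2,\xi_3)=(\Xi_B,|x|e_B,\sm_B+\sm_B^{1/2})$. Since $\sum_B\xi_3\le C\sqrt n$, for $|x|\ge CL/\zeta$ we obtain
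\[
|\Pi|\le\Big(\prod_{B\in\cL}t_B^L\Big)\exp\Big(\sum_B\Xi_B+2\zeta|x|\sum_Be_B+C'\sqrt n\Big).
\]
As $2\zeta\le\frac12$ and $C'\sqrt n\le n+C'^2$, Lemma~\ref{lem:decouple} gives
\[
\E|\Pi|\le C'\Big(\prod_{B\in\cL}t_B^L\Big)\exp\big(Cn+2\zeta|x|[w]^2\big).
\]
We have $t_B\le\vartheta^{(j(B)+1)/8}$, except for leaves of level at most $C$, which are boundedly many. Also $\sum_{B\in\cL}(j(B)+1)\ge|\cT|$. Hence $\prod t_B^L\le e^{CL-L|\cT|/C}$, and \eqref{eq:small} follows from \eqref{eq:pref}.
\end{proof}

\section{Laplace integrals up to the imaginary direction}\label{sec:contour}

This section is devoted to the integrals $I(x)$ of \eqref{eq:sum}. We prove the following estimate.

\begin{proposition}\label{prop:term}
There is a constant $C$ with the following property. For every $L$ there is $C'$, independent of $N$, $\cT$ and $(\tau_B)$, such that $I$ is holomorphic on $\{\re x>C'\}$ and satisfies there, for suitable numbers $I_j$,
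\[
\Big|I(x)-\sum_{j<m}I_jx^{-j}\Big|\le e^{Cn-L|\cT|/C}\,C'^{\,m+1}\,m!\,|x|^{-m}\qquad(m\ge0).
\]
\end{proposition}

\subsection{Convexity estimates}

Let $H_u(\eta)=\cQ(\eta)+\sum\pi_s\nu(s)k_s^2e^{k_su_s}\eta_s^2$ be the Hessian of $S$ at $u\in\R^\cS$. Let $S_2=\frac12H_0$ be the quadratic part of $S$. Since $|e^{it}-1-it|\le t^2/2$ for all real $t$, we have
\begin{equation}\label{eq:taylor}
\big|S(u+i\eta)-S(u)-i\langle\nabla S(u),\eta\rangle\big|\le\tfrac12H_u(\eta)\qquad\text{for all real }u,\eta .
\end{equation}
No smallness of $\eta$ is needed here.

\begin{lemma}\label{lem:convex}
Let $u$ be real and $q=\mathbf Qu$.
\begin{enumerate}
\item $\sM(u)+|\bar u|\le C(1+S(u))$, $\ \sum_sq_s^2\le C\cQ(u)$, and $|u_s-\bar u|^2\le CnS(u)$.
\item $\|u\|^2/C\le S_2(u)\le C\|u\|^2$, and $|S(w)-S_2(w)|\le C\|w\|^3$ for complex $\|w\|\le1$. Moreover $S(u)\ge\min(1,\|u\|^2)/C$.
\item $S(u)\le\langle\nabla S(u),u\rangle$ and $H_u(u)\le C\max(1,S(u))\,\langle\nabla S(u),u\rangle$.
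\end{enumerate}
\end{lemma}

\begin{proof}
By Jensen's inequality, $\sum\pi_s\nu(s)f(w_s)\le\int f(h_w)\dd\nu$ for convex $f$. In particular, Lemma~\ref{lem:cells}(2) gives
\begin{equation}\label{eq:trud}
\sum_s\pi_s\nu(s)\exp\big(|w_s-\bar w|^2/C[w]^2\big)\le C,
\end{equation}
and the same bound holds for each single term without its factor $\pi_s$.

For (1), the function $e^t-1-t$ is at least $\frac12e^t-1$ and at least $|t|-1$, which gives the first bound. The second follows from Lemma~\ref{lem:gauss}. The third follows from \eqref{eq:trud}, as $\nu(s)\ge C^{-n}$.

In (2), the lower bound on $S_2$ is the Cauchy--Schwarz inequality for $\bar u$, and the two upper bounds follow from \eqref{eq:trud}. They give the last claim for small $\|u\|$, and it extends because $S$ increases along rays.

The first part of (3) is convexity. For the second, note that
\[
\langle\nabla S(u),u\rangle=\cQ(u)+\sum_s\pi_s\nu(s)(e^{k_su_s}-1)k_su_s .
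\]
Let $K=C_0(1+S(u))$ with $C_0$ large. For $t\le K$ we have $e^tt^2\le(1+K)(e^t-1)t$, which settles the sites with $k_su_s\le K$. At the other sites $u_s>K\ge2|\bar u|$, and $K\ge C_0(1+\cQ(u)/2)$. Hence the exponent in \eqref{eq:trud} is at least $3u_s+1/\cQ(u)$ if $C_0$ is large enough. These sites therefore contribute at most $Ce^{-1/\cQ(u)}\le C\cQ(u)$ to $H_u(u)$.
\end{proof}

\subsection{The contour}\label{sub:contour}

Write $x=|x|e^{-i\psi}$ with $|\psi|<\pi/2$, and $\gamma=|\gamma|e^{i\psi/2}$. Let $\mathrm{cl}(t)=\max(-1,\min(t,1))$ and $\sM_0=4|\nu|+2$. Given small constants $\delta,r,\delta'$, consider the three vector fields
\[
\eta_1=\frac{\delta\,u}{\max(1,S(u))},\qquad
\eta_2=\delta\,\mathrm{cl}\Big(\frac{\sM(u)}{\sM_0}-1\Big)^{\!+}\one,\qquad
\eta_3=\delta'\,\mathrm{cl}\Big(\frac{\|u\|}r-1\Big)^{\!+}\big(\mathrm{cl}(q_s)\big)_{s\in\cS},
\]
where $\one=(1,\dots,1)$ and $q=\mathbf Qu$. The contour is the graph
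\[
w(u)=u+i\sin\psi\;\eta(u),\qquad\eta=\eta_1+\eta_2+\eta_3 .
\]
The field $\eta_1$ gains a factor $e^{-|x|/C}$ away from the origin, and $\eta_2$ controls large masses. The field $\eta_3$ localizes each variable at the scale $|x|^{-1/2}$, which compensates the prefactor $x^{n/2}$. Put
\[
\Gamma(u):=1+\sM(u)+\sum_{s\in\cS}\min(q_s^2,|q_s|).
\]

\begin{lemma}\label{lem:contour}
There is $\delta\in(0,\frac12)$ such that, for every small $r$, one can choose $\delta'$ and $c_1>0$ with the following properties. All these constants depend only on the data and, apart from $\delta$, on $r$.
\begin{enumerate}
\item If $\|u\|\le r$, then $w(u)=(1+i\delta\sin\psi)u$.
\item If $\|u\|\ge r$, then $\re\big(xS(w(u))\big)\ge\frac12\re(x)S(u)+c_1|x|\Gamma(u)$.
\item For all $u$ and $t\in[0,1]$, the point $w_t=u+it\sin\psi\,\eta(u)$ satisfies
\begin{gather*}
\re\big(xS(w_t)\big)\ge\re(x)S(u),\qquad[w_t]^2+|\bar w_t|\le C(1+S(u)),\\
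|\det\partial_uw_t|\le C^n(1+S(u))^6 .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r$ small enough that $S\le1$ on $\{\|u\|\le r\}$. There $\sM\le2S+2|\nu|\le\sM_0$, which gives (1).

Set $\mathsf g(\xi)=\langle\nabla S(u),\xi\rangle-\frac32H_u(\xi)$ and $\mathsf g=\mathsf g(\eta_1)+\mathsf g(\eta_2)+\mathsf g(\eta_3)$. By \eqref{eq:taylor} and $H_u(\eta)\le3\sum_iH_u(\eta_i)$, we have for $t\in[0,1]$
\begin{equation}\label{eq:gain}
\re\big(xS(w_t)\big)\ge\re(x)S(u)+t|x|\sin^2\psi\;\mathsf g .
\end{equation}
For small $\delta$, Lemma~\ref{lem:convex}(3) gives $\mathsf g(\eta_1)\ge\frac\delta2\min(1,S(u))$. When $\sM\ge\sM_0$ we have $\langle\nabla S,\one\rangle\ge\sM/2-\kappa\ge\sM/4$, while $H_u(\one)\le\sM$. So for $\delta\le1/12$ we have $\mathsf g(\eta_2)\ge0$, and $\mathsf g(\eta_2)\ge\delta\sM/8$ when $\sM\ge2\sM_0$. Consequently there is $c_r>0$ such that
\[
\mathsf g(\eta_1)+\mathsf g(\eta_2)\ge c_r(1+\sM)\qquad\text{for }\|u\|\ge r .
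\]
The coordinates of $\eta_3$ are bounded by $\delta'$, and $\cQ(\eta_3)\le C\sum_s\eta_{3,s}^2$. Writing $\chi$ for the scalar cut-off in $\eta_3$, we get for small $\delta'$
\[
\mathsf g(\eta_3)\ge\delta'\chi\Big(\tfrac12\sum_s\min(q_s^2,|q_s|)-C(1+\sM)\Big).
\]
Take $\delta'$ small compared with $c_r$. We have $\chi=1$ when $\|u\|\ge2r$, and $\sum q_s^2\le C$ otherwise. So $\mathsf g\ge0$ everywhere, and $\mathsf g\ge2c_1\Gamma$ on $\{\|u\|\ge r\}$ for some $c_1>0$. On that set we also have $S\ge2c_1\Gamma$ by Lemma~\ref{lem:convex}, after decreasing $c_1$. Since $\frac12\cos\psi+\sin^2\psi\ge\frac12$, (2) follows from \eqref{eq:gain}, and so does the first claim of (3).

The second claim of (3) follows from $\cQ(\eta_1)\le\cQ(u)$, $\cQ(\eta_2)=0$ and $\cQ(\eta_3)\le C\sum q_s^2$, together with $|\bar\eta|\le C$.

Finally, $\eta$ is locally Lipschitz. Almost everywhere its differential is the sum of an operator of norm at most $C$ and of three operators of rank one, which come from differentiating the three scalar factors. By Lemma~\ref{lem:convex}(1), these three have norm at most $Cn(1+S)^2$. Thus all but three of the singular values of $\partial_uw_t$ are at most $C$, and the Jacobian bound follows.
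\end{proof}

We now justify the deformation. For fixed $x$, $N$, $L$ and $\cT$, the function $\Pi$ is a finite linear combination of exponentials $\exp(\beta\bar w+\ell(w)+\ell'(X^\perp))$. Here $\beta\ge0$, the forms $\ell,\ell'$ are linear, and $\ell(\one)=0$. At the point $w_t$ we have $|\ell(w_t)|=O(\sqrt{1+S(u)})$. Jensen's inequality gives $e^{\bar u/2}\le C(1+\sM(u))$. Combining this with \eqref{eq:pref}, we find that $\cA(w_t,\gamma)=O(e^{CS(u)})$. The same holds with $\E|\Pi|$ in place of $\E[\Pi]$. Only the implied constant depends on $x,N,L,\cT$, and it is locally uniform in $x$.

By Lemma~\ref{lem:convex}(1), $S$ grows at least linearly. So for $\re x>C+1$ the integral $I(x)$ converges absolutely and is holomorphic in $x$. By Lemma~\ref{lem:contour}(3) and Stokes' theorem, it may be computed on the contour $w(u)$. We split it as $I=I_>+I_<$, according to whether $\|u\|>r$ or $\|u\|\le r$.

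\subsection{Proof of Proposition~\ref{prop:term}}

The constants are chosen in the following order: $\delta$, then $r$ as required in the estimate of $I_<$, then $\delta'$ and $c_1$, and then $\eps$. None of them depends on $L$. We abbreviate $\Theta=e^{Cn-L|\cT|/C}$, allowing $C$ to change.

\subsubsection{Large fields}
Take $\eps\le c_1/2$. By \eqref{eq:large} and Lemma~\ref{lem:contour}, for $\re x\ge C'$,
\[
|I_>|\le C'\Theta\,|x|^{n/2}\cD^{-1/2}\int_{\R^\cS}\exp\Big(-S(u)-\tfrac{c_1}2|x|\Gamma(u)\Big)\dd u .
\]
We use the coordinates $\bar u$ and $(q_s)_{s\ne s_0}$, in which $\mathrm du=\cD\dd\bar u\prod_{s\ne s_0}\mathrm dq_s$. We have $e^{-S(u)}\le Ce^{-|\bar u|/C}$, and
\[
\int_\R\exp\big(-\tfrac{c_1}2|x|\min(q^2,|q|)\big)\dd q\le C|x|^{-1/2}.
\]
Since $\cD\le C^n$, it follows that
\begin{equation}\label{eq:Ilarge}
|I_>|\le C'\Theta\,|x|^{1/2}e^{-c_1|x|/2}\le\Theta\,C'^{\,m+1}m!\,|x|^{-m}\qquad\text{for all }m .
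\end{equation}

\subsubsection{Small fields}
Let $\lambda=(1+i\delta\sin\psi)e^{-i\psi/2}$. Then $|\lambda|^2\le2$, $\re\lambda>0$, and
\[
\re\lambda^2=\cos\psi\,(1-\delta^2\sin^2\psi)+2\delta\sin^2\psi\ge\delta .
\]
Hence $\re S_2(\lambda\xi)\ge c_2\|\xi\|^2$ for real $\xi$, with $c_2=\delta/C$. The substitution $u=|\gamma|\xi$ gives
\[
I_<=\frac{\lambda^n}{(2\pi)^{n/2}\cD^{1/2}}\int_{\|\xi\|\le r/|\gamma|}e^{-S_2(\lambda\xi)}\,U(\gamma,\lambda\xi)\dd\xi,
\]
where
\[
U(t,v):=\exp\big(-t^{-2}(S-S_2)(tv)\big)\,\cA(tv,t).
\]
Let $\gamma_2=\gamma_2(L,\eps)$ be such that \eqref{eq:small} holds for $|\gamma|\le\gamma_2$, and put $\rho(\xi)=\min(\gamma_2,2r/\|\xi\|)$. For $0<|t|\le\rho(\xi)$ we have $\|t\lambda\xi\|\le3r\le1$. So Lemma~\ref{lem:convex}(2) and \eqref{eq:small} give
\[
|U(t,\lambda\xi)|\le C'\Theta\,e^{(Cr+2\eps)\|\xi\|^2}\le C'\Theta\,e^{c_2\|\xi\|^2/2},
\]
provided $r$ and $\eps$ are small compared with $c_2$. In particular the singularity at $t=0$ is removable. Write $U(t,v)=\sum_{j\ge0}U_j(v)t^j$; the $U_j$ are polynomials.

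Assume $|\gamma|\le\gamma_2/2$. Then $|\gamma|\le\rho(\xi)/2$ exactly when $\|\xi\|\le r/|\gamma|$. Cauchy's estimates, used in this case and in the opposite one, give for all real $\xi$
\[
\Big|\one_{\|\xi\|\le r/|\gamma|}\,U(\gamma,\lambda\xi)-\sum_{j<2m}U_j(\lambda\xi)\gamma^j\Big|\le C'\Theta\,e^{c_2\|\xi\|^2/2}\Big(\frac{4|\gamma|}{\rho(\xi)}\Big)^{2m}.
\]
Moreover $\rho(\xi)^{-2m}\le C'^{\,m}m!\,e^{c_2\|\xi\|^2/4}$, and $\cD^{-1/2}\int e^{-c_2\|\xi\|^2/4}\dd\xi=(4\pi/c_2)^{n/2}$. Therefore
\begin{equation}\label{eq:Ismall}
\Big|I_<-\sum_{j<2m}\tilde I_j\gamma^j\Big|\le\Theta\,C'^{\,m+1}m!\,|x|^{-m},
\end{equation}
where
\[
\tilde I_j:=\frac{\lambda^n}{(2\pi)^{n/2}\cD^{1/2}}\int_{\R^\cS}e^{-S_2(\lambda\xi)}U_j(\lambda\xi)\dd\xi .
\]
This expression is holomorphic in $\lambda$ on $\{|\arg\lambda|<\pi/4\}$ and constant for $\lambda>0$. It therefore does not depend on $\lambda$, nor on $x$. It vanishes for odd $j$, because $U(-t,-v)=U(t,v)$. Adding \eqref{eq:Ilarge} and \eqref{eq:Ismall} proves Proposition~\ref{prop:term} with $I_j=\tilde I_{2j}$. \qed

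\section{Borel summability and its consequences}\label{sec:proof}

It remains to sum over trees and to remove the cut-off. We then apply the Nevanlinna--Sokal theorem \cite{Sok} in the following form. Suppose that a function $f$ is holomorphic on $\{\re x>R\}$ and satisfies the bounds \eqref{eq:sokal} there. Then $\cB(t)=\sum f_jt^j/j!$ converges near $0$ and continues to a uniform neighbourhood of $\R_+$, where it has at most exponential growth. Moreover $f(x)=x\int_0^\infty e^{-xt}\cB(t)\dd t$ for $\re x$ large enough.

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Summation over trees}
There are at most $C^{i+1}$ trees with $i$ cells. Each has at most $i$ leaves and $n\le C(i+1)$, and $\varpi$ has mass $2$. We now fix $L$ so large that
\[
\sum_\cT2^{|\cT|}e^{Cn-L|\cT|/C}\le C
\]
uniformly in $N$. By \eqref{eq:sum} and Proposition~\ref{prop:term}, there are $R$ and $C$, independent of $N$, such that $F_N$ extends holomorphically to $\{\re x>R\}$ and satisfies
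\begin{equation}\label{eq:FN}
\Big|F_N(x)-\sum_{j<m}F_{N,j}\,x^{-j}\Big|\le C^{m+1}m!\,|x|^{-m}\qquad(m\ge0).
\end{equation}
By uniqueness of asymptotic expansions, the $F_{N,j}$ are the coefficients that Laplace's method gives for the finite-dimensional integral $F_N$. They satisfy $|F_{N,j}|\le C^{j+1}j!$.

\subsubsection{Removing the cut-off}
Let $\gamma>0$ be small and fix $c$. We claim that $M^N\to M$ in $L^2$. Treat the bulk and boundary parts separately. The second moments and the mixed moment of $M^N$ and $M$ are double integrals of $e^{2kc}\exp(\hbar(k\omega(z)+k\omega(z')+k^2G(z,z')))$, in which $\omega$ and $G$ are averaged at level $N$ in both variables, in one, or in neither. The integrands converge almost everywhere by the martingale convergence theorem. They are bounded in $L^2(\nu\otimes\nu)$ by Jensen's inequality, since $G$ and $\omega$ are exponentially integrable. This proves the claim.

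So the integrand of $F_N(x)$ converges for each $c$. For $c<0$ it is dominated by $e^{x|\nu|+(x\kappa+\theta)c}$. For $c>0$, observe that $\theta$ is an arbitrary real parameter in Sections~\ref{sec:tree} and~\ref{sec:contour}. The case $m=0$ of \eqref{eq:FN}, with $\theta+1$ in place of $\theta$, shows that the region $c>c_0$ contributes $O(e^{-c_0})$ uniformly in $N$. Hence $F_N(x)\to F(x)$ for all large real $x$.

Increase $R$ accordingly. By Vitali's theorem, $F_N$ converges on $\{\re x>R\}$ to a holomorphic extension of $F$. Along a subsequence every $F_{N,j}$ converges, so $F$ satisfies \eqref{eq:FN} with the limiting coefficients. These are determined by $F$, so the full sequences converge. They are real, because $F$ is real on the real axis.

The leading coefficient is positive. Indeed, for $|c|\le\gamma$ we have $\E M-|\nu|-\kappa c=O(\hbar)$. Restricting \eqref{eq:F} to this interval and using Jensen's inequality gives $F(x)\ge1/C$ for large real $x$.

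By Lemma~\ref{lem:reduce}, $\widehat\cC$ is $F$ times a positive constant times $e^{G(\fm_1,\fm_1)/2x}$. Multiplication by this convergent series in $1/x$ preserves bounds of the form \eqref{eq:FN}. This proves (1). Statement (2) follows from the Nevanlinna--Sokal theorem, after increasing $R$ and $C$. \qed

\subsection{Proof of Corollary~\ref{cor:free}}

The case $m=1$ of \eqref{eq:sokal} gives $|\widehat\cC(x)-f_0|\le C^2/|x|$, which proves the first two claims.

Integration by parts in \eqref{eq:borel} gives
\[
\widehat\cC(x)/f_0=1+\int_0^\infty e^{-xt}b(t)\dd t,\qquad b=\cB'/f_0 .
\]
On a slightly thinner neighbourhood of $\R_+$, which we take convex, $b$ is holomorphic and $|b(t)|\le Ce^{R|t|}$. Its convolution powers are then holomorphic there and satisfy
\[
|b^{*m}(t)|\le C^m\frac{|t|^{m-1}}{(m-1)!}\,e^{R|t|}.
\]
The series $\sum_{m\ge1}(-1)^{m-1}b^{*m}/m$ therefore defines a holomorphic function on that neighbourhood, bounded by $Ce^{(R+C)|t|}$. Its Taylor series is the Borel transform of $\log(\sum_jf_jx^{-j}/f_0)$, in the convention where $x^{-j}$ corresponds to $t^{j-1}/(j-1)!$. For $\re x>R+C$ its Laplace transform is $\log(\widehat\cC(x)/f_0)$. \qed

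\end{document}
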